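\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[textwidth=16cm,textheight=22cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\ot}{\otimes}
\newcommand{\op}{\oplus}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Asymmetric manifolds with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

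\begin{abstract}
We prove that every finitely presented group is the fundamental group of a closed manifold on which no nontrivial finite group acts effectively. More generally, we show that every closed manifold of dimension at least $30$, orientable or not, loses all periodic homeomorphisms after a connected sum with a suitable simply connected manifold. The conclusion depends only on the homotopy type, and it survives stabilization by products of spheres near the middle dimension. The proof combines Borel's localization theorem with a rigidity property of tuples of symmetric bilinear forms, which tolerates errors of bounded rank and holds modulo all primes at once.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper lies between the theory of transformation groups and the linear algebra of tensors. Our aim is to produce manifolds without symmetry by a mechanism that is indifferent to the fundamental group.

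A closed connected topological manifold is \emph{asymmetric} if its homeomorphism group is torsion-free. Equivalently, $\BZ/p$ does not act effectively on it for any prime $p$. On a smooth asymmetric manifold every Riemannian metric has trivial isometry group. The classical examples \cite{CRW,Bloomberg,Schultz} owe their asymmetry to a carefully chosen infinite fundamental group, which leaves the question of \emph{which groups are fundamental groups of asymmetric manifolds}. The case of the trivial group is a problem posed by Raymond and Schultz in 1976, see \cite{PuppeSurvey}.

For an arbitrary group one has to work with the cohomology ring instead. There are two obstacles.
\begin{itemize}
\item \emph{Uncontrolled classes.} The group brings cohomology classes of its own. A periodic map may move them, mix them with other classes, and create differentials in the spectral sequence of the Borel construction.
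\item \emph{Conjugations.} A ring concentrated in even degrees always has the automorphism that multiplies degree $2j$ by $(-1)^j$. It is often induced by an involution \cite{Olbermann}.
\end{itemize}

We do three things: (i) we construct integral tensors that remain rigid up to errors of bounded rank in every characteristic, (ii) we build them into a simply connected manifold $M$ whose cohomology admits no conjugation, and (iii) we prove that adding $M$ as a connected summand destroys all finite symmetry.

\subsection{Results on asymmetric manifolds}

\begin{theorem}\label{main}
Let $n\geq 30$ and $\beta\geq 3$. There is a closed, simply connected, stably parallelizable smooth $n$-manifold $M$ with the following property. Let $N$ be a closed connected topological $n$-manifold such that each of the groups $H^j(N;\BZ)$ with $j\leq 6$ or $j\geq n-7$ is generated by $\beta$ elements. Then every closed manifold homotopy equivalent to $N\# M$ is asymmetric.
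\end{theorem}

Theorem~\ref{main} is proved in \S\ref{mainsect}. Every closed connected $N$ satisfies the hypothesis for some $\beta$. In each dimension $n\geq4$, every finitely presented group is the fundamental group of a closed orientable smooth manifold, and $\pi_1(N\# M)=\pi_1(N)$. This answers the question above:

\begin{corollary}\label{groups}
For every finitely presented group $\pi$ and every $n\geq 30$ there is a closed orientable smooth asymmetric $n$-manifold with fundamental group $\pi$.
\end{corollary}

Nothing is assumed about the middle cohomology of $N$, so one may add handles there indefinitely:

\begin{corollary}\label{stable}
With $N$ and $M$ as in Theorem~\ref{main}, the connected sum of $N\# M$ with any number of products $S^a\times S^{n-a}$, $8\leq a\leq n-8$, is asymmetric. In particular, there are infinitely many homotopy types in Corollary~\ref{groups} for each $\pi$ and $n$.
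\end{corollary}

\begin{example}
The manifold $M$ must depend on $\beta$. If $N$ is $M$ with the opposite orientation, then $N\# M$ is a double and has a reflection.
\end{example}

\subsection{Almost self-adjoint maps and their uses}

Let $k$ be a field and let $\mu=(\mu_1,\dots,\mu_c)$ be a tuple of symmetric bilinear forms on $k^b$. For $v\in k^c$ write $\mu_v=\sum_h v_h\mu_h$. Scalars are self-adjoint for all the $\mu_v$. We need a converse for maps that are only partially defined and are self-adjoint only for most of the forms.

\begin{definition}\label{rigiddef}
The tuple $\mu$ is \emph{$(e,s)$-rigid} if the following holds. Suppose $D\subseteq k^b$ is a subspace, $\Lambda\subseteq k^c$ is a subspace of codimension at most $e$, and $L\colon D\to k^b$ is a linear map with
\begin{equation}\label{selfadj}
\mu_v(Ly,z)=\mu_v(y,Lz)\qquad\text{for all } y,z\in D,\ v\in\Lambda .
\end{equation}
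Then $\rank(L-\lambda\Id_D)<4s$ for some $\lambda\in k$.
\end{definition}

\begin{theorem}\label{forms}
Fix integers $e\geq0$, $q\geq2$ and $c\geq e+5q$. For all sufficiently large $s$, and $b=qs$, there is a tuple $\mu$ of $c$ symmetric bilinear forms on $\BZ^b$ such that
\begin{enumerate}
\item\label{formsp} the reduction of $\mu$ is $(e,s)$-rigid over $\BF_p$ for every prime $p$,
\item\label{formsQ} the $\mu_h$ are linearly independent over $\BQ$, and $\pm\Id$ are the only elements of finite order in $\GL_b(\BQ)$ that preserve their span.
\end{enumerate}
\end{theorem}

Theorem~\ref{forms} is proved in \S\ref{formsect}. These tuples will be cup products on blocks of $H^2(M)$. Suppose $\BZ/p$ acts on $N\# M$ with fixed set $F$. We reach a contradiction in four steps.
\begin{enumerate}
\item The action fixes most of $H^2(M)$ (Proposition~\ref{trivial}).
\item Associativity in equivariant cohomology produces solutions of \eqref{selfadj}. It follows that most classes of degree two have weight zero at all fixed points (Proposition~\ref{pure}).
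\item Hence many products of degree close to $n$ survive on $F$ (Lemma~\ref{survive}).
\item By duality, many classes of low degree are supported on $F$. Their products cannot be those of $M$ unless $F$ is the whole manifold (\S\ref{endsect}).
\end{enumerate}
The cohomology of $N$ enters each step only as an error of bounded dimension.

\subsection{Previous work on asymmetric manifolds}

The first asymmetric manifolds, due to Conner, Raymond and Weinberger \cite{CRW}, are aspherical. Bloomberg \cite{Bloomberg} obtained further examples as connected sums, and Schultz \cite{Schultz} found examples among manifolds that map to a torus with nonzero degree.

The principle that a cohomology ring with few automorphisms and few deformations prevents group actions is Puppe's \cite{PuppeDef,Puppe6}, and his work is the closest to ours. He used it to construct simply connected $6$-manifolds with no orientation-preserving periodic maps. Kreck's argument for excluding the remaining involutions had a gap \cite{Kreck}. That generic spaces of quadrics define algebras with few deformations goes back to Iarrobino and Emsalem \cite{IE} and Shafarevich \cite{Shaf}. For $D=k^b$ and $\Lambda=k^c$, equation \eqref{selfadj} is the two-factor version of the equations defining the centroid, or 111-algebra, of a tensor, see \cite{JLP}.

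The rigidity used by Puppe is a property of the whole cohomology ring, so it says nothing once an arbitrary summand is added. Definition~\ref{rigiddef} is designed to remove this restriction.

\subsection{Open questions and future directions}

\subsubsection{Small dimensions}
We have not optimized the bound $n\geq30$. In which dimensions does Corollary~\ref{groups} hold?

\subsubsection{Covering spaces}
If $\pi$ is infinite, can the manifold in Corollary~\ref{groups} be chosen so that it is not a nontrivial cover of any orbifold? One would have to treat finite covers of unbounded degree, in which the errors are no longer small.

\subsection{Overview}

In \S\ref{formsect} we prove Theorem~\ref{forms}, and in \S\ref{Msect} we construct $M$. In \S\ref{review} we collect what we need about actions of $\BZ/p$. In \S\ref{actionsect} we determine the action on degree two cohomology, and in \S\ref{weightsect} we study the weights at the fixed points. In \S\ref{mainsect} we prove Theorem~\ref{main}.

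\subsection{Definitions/Notation}\label{defs}

From \S\ref{Msect} on, $n$ and $\beta$ are fixed, and we set
\begin{gather*}
n=2m+d\ \text{ with } d\in\{6,7\},\qquad e=7\beta,\qquad q=40m,\\
c_i=e+5q+i\ \ (1\leq i\leq m),\qquad b=qs .
\end{gather*}
Thus $m\geq12$. The integer $s$ is sufficiently large in terms of $n$ and $\beta$. Constants implied by $O(\cdot)$ depend only on $n$ and $\beta$. In particular they are independent of $s$, of $N$, and of the prime $p$.

We write $x(j)$ for the $j$-th coordinate of a vector $x$. The cohomology of fixed sets is \v{C}ech cohomology.

\section{Proof of Theorem~\ref{forms}}\label{formsect}

\subsection{Preliminary results}

Call a tuple $\mu$ over a field $k$ \emph{bad} if there are a subspace $\Lambda\subseteq k^c$ of codimension at most $e$ and linearly independent vectors $y_1,\dots,y_s,y_1',\dots,y_s'\in k^b$ with
\begin{equation}\label{bad}
\mu_v(y_j',y_l)=\mu_v(y_j,y_l')\qquad\text{for all } j<l,\ v\in\Lambda .
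\end{equation}

\begin{lemma}\label{notbad}
A tuple that is not bad is $(e,s)$-rigid.
\end{lemma}

\begin{proof}
Let $L$ satisfy \eqref{selfadj}. Choose $y_1,\dots,y_r\in D$, with $r$ maximal, such that the $2r$ vectors $y_j,Ly_j$ are linearly independent. Let $H$ be their span. Since $\mu$ is not bad, $r<s$.

Let $D_1$ be a complement to $D\cap H$ in $D$. By maximality, each nonzero $y\in D_1$ satisfies $Ly\equiv\lambda(y)y \bmod H$ for a unique $\lambda(y)\in k$. Proportional vectors have the same $\lambda$. So do independent vectors $y,z$, as one sees from $y+z$. Thus $\lambda$ is constant and $(L-\lambda\Id)D_1\subseteq H$. The rank of $L-\lambda\Id$ on $D$ is therefore at most $\dim H+\dim(D\cap H)\leq4r$.
\end{proof}

The next lemma is a weak form of Ekedahl's sieve \cite{Ekedahl}.

\begin{lemma}\label{sieve}
Let $f,h,f_0\in\BZ[X_1,\dots,X_a]$ be nonzero, with $f$ and $h$ coprime over $\BQ$. Let $P\geq1$ be divisible by all primes that are at most $\deg f$ or divide every coefficient of $f$. Then each residue class in $\BZ^a$ modulo $P$ contains a point $x$ such that $f_0(x)\neq0$ and no prime $p\nmid P$ divides both $f(x)$ and $h(x)$.
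\end{lemma}

\begin{proof}
Residue classes are Zariski dense, so the given class contains a point $x_0$ with $f(x_0)f_0(x_0)\neq0$. Choose $u\in\BZ^a$ such that
\begin{itemize}
\item $f(x_0+Pu)\not\equiv0\bmod p$ for each prime $p\nmid P$ dividing $f(x_0)$, and
\item the complex line $x_0+\BC u$ misses $\{f=h=0\}$.
\end{itemize}
The first requirement is met on a whole residue class, because $f$ is a nonzero function on $\BF_p^a$ when $p\nmid P$. The second is met outside a hypersurface, because $\{f=h=0\}$ has codimension at least two.

The polynomials $f(x_0+TPu)$ and $h(x_0+TPu)$ are coprime in $\BQ[T]$, so the ideal they generate in $\BZ[T]$ contains an integer $R\neq0$. Only primes dividing $R$ can divide both values. For each such prime $p\nmid P$, the first polynomial is nonzero modulo $p$ at $T=0$ or at $T=1$. Choose $T$ accordingly by the Chinese remainder theorem, avoiding the finitely many roots of $f_0(x_0+TPu)$.
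\end{proof}

\subsection{The condition over $\BQ$}\label{Qsect}

We show that \eqref{formsQ} holds outside a hypersurface $\{f_0=0\}$ in the space of tuples. Linear independence is a nonempty open condition for large $b$. The elements of finite order in $\GL_b(\BQ)$ lie in finitely many conjugacy classes of $\GL_b(\BC)$, so it suffices to treat a single non-scalar class.

Let $\gamma$ be in this class, and let $b_\alpha$ be the multiplicity of its eigenvalue $\alpha$. The class has dimension $\Delta=b^2-\sum_\alpha b_\alpha^2\geq2(b-1)$. An eigenspace of $\gamma$ on symmetric bilinear forms has dimension
\[
\frac12\Big(\sum_\alpha b_\alpha b_{\lambda/\alpha}+\sum_{\alpha^2=\lambda}b_\alpha\Big)\leq\frac12\Big(\sum_\alpha b_\alpha^2+b\Big)
\]
for some $\lambda$, so it has codimension at least $\Delta/2$.

If $\gamma$ preserves the span of an independent tuple $\mu$, then $\gamma^*\mu=\eta\mu$ for a diagonalizable $\eta\in\GL_c(\BC)$. For fixed $\gamma$ and $\eta$ these are at least $c\Delta/2$ independent linear conditions on $\mu$. As $\gamma$ and $\eta$ vary, the solutions form a set of codimension at least
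\[
c\Delta/2-\Delta-c^2\geq2(b-1)-c^2 .
\]
This is positive for large $s$.

\subsection{The condition modulo all primes}

Present $\Lambda$ as the kernel of an $e\times c$ matrix. The data $(\Lambda,y,y')$ then range over an open subset of an affine space of dimension $ec+2sb$. In a basis containing the $y_j$ and $y'_j$, the equations \eqref{bad} identify disjoint pairs of entries of $\mu_v$. For fixed data they therefore impose at least $(c-e)\binom s2$ independent linear conditions on $\mu$, over any field. For large $s$,
\begin{equation}\label{excess}
(c-e)\binom s2-2sb-ec\ \geq\ \frac{qs^2-5qs}{2}-ec\ \geq\ 2 .
\end{equation}
This has two consequences. First, over $\BF_p$ the bad tuples make up at most a fraction $p^{-2}$ of all tuples. Second, the bad tuples over $\BC$ lie in a subvariety of codimension at least two defined over $\BQ$. Hence they are common zeros of two coprime integer polynomials $f$ and $h$. The solutions of \eqref{bad} form a scheme of finite type over $\BZ$, so $f$ and $h$ also vanish on all bad tuples over $\BF_p$, for every $p$ outside a finite set.

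Enlarge this finite set so that its product $P$ is as in Lemma~\ref{sieve}. Choose a residue class modulo $P$ that is not bad modulo any $p\mid P$. Lemma~\ref{sieve}, with $f_0$ from \S\ref{Qsect}, gives an integral tuple that satisfies \eqref{formsQ} and is bad modulo no prime. It satisfies \eqref{formsp} by Lemma~\ref{notbad}.\qed

\section{Construction of the simply connected summand}\label{Msect}

For $1\leq i\leq m$ let $\mu^i$ be a tuple of $c_i$ forms on $\BZ^b$ given by Theorem~\ref{forms}. Put
\[
\Omega=\{4,5,\dots,b\}^m,\qquad Z=\prod_{\omega\in\Omega}S^d ,
\]
and let $y_\omega\in H^d(Z)$ be the standard generators.

\begin{proposition}\label{Mprop}
There is a closed, simply connected, stably parallelizable smooth $n$-manifold $M$ with the following properties, for coefficients $R=\BZ$, $\BQ$ or $\BF_p$.
\begin{enumerate}
\item\label{Mlow} $H^1(M)=H^3(M)=0$, and
\[
H^2(M)=\bigoplus_iV_i,\qquad H^4(M)=\bigoplus_iR^{c_i}\ \op\ \bigoplus_{i<j}V_i\ot V_j,\qquad V_i=R^b .
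\]
The product $V_i\times V_i\to R^{c_i}$ is $\mu^i$, and the product $V_i\times V_j\to V_i\ot V_j$ is the tensor product.
\item\label{Msign} $H^5(M)$ has a basis $u_1,u_2,u_3$. Let $x_{i,1},\dots,x_{i,b}$ be the standard basis of $V_i$. For every $5$-element set $S\subset\{1,\dots,m\}$,
\begin{equation}\label{signrel}
u_2u_3=\prod_{i\in S}x_{i,1},\qquad u_3u_1=\prod_{i\in S}x_{i,2},\qquad u_1u_2=\prod_{i\in S}x_{i,3}.
\end{equation}
These three classes are linearly independent over $\BQ$.
\item\label{Mdim} $H^j(M)$ has rank $O(b^3)$ for $j<d$, and $H^d(M)$ has rank $|\Omega|+O(b^3)$.
\item\label{Mtop} There is a graded linear map $\rho\colon H^{\leq14}(M)\to H^*(Z)$ that preserves products of total degree at most $14$ and is onto in degree $d$. If $y\in H^d(M)$ has $\rho(y)=\sum a_\omega y_\omega$, and $x_i\in V_i$, then
\begin{equation}\label{top}
\langle y\,x_1\cdots x_m,[M]\rangle=\sum_{\omega\in\Omega}a_\omega\,x_1(\omega_1)\cdots x_m(\omega_m).
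\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\pi_3$ of a wedge of $b$ two-spheres is the group of symmetric integral $b\times b$ matrices, and attaching a $4$-cell along an element makes that matrix the cup product form \cite[Ch.~V, \S1]{MH}. Attach $c_i$ cells along the forms of $\mu^i$ to a wedge $S^2_{i,1}\vee\dots\vee S^2_{i,b}$, and call the result $X_i$. Put
\[
K_1=X_1\times\dots\times X_m\times(S^5)^3,\qquad K_0=K_1\times Z .
\]
Let $u_1,u_2,u_3$ be the generators of the cohomology of the $5$-spheres. The differences of the two sides of the equations \eqref{signrel} define a map from $K_0$ to a product of copies of $K(\BZ,10)$. Let $K$ be its homotopy fiber.

The space $K$ is simply connected and of finite type, the relations \eqref{signrel} hold in it, and $H^j(K)=H^j(K_0)$ for $j\leq8$. By the Serre exact sequence, the kernel of $H^{10}(K_0;\BQ)\to H^{10}(K;\BQ)$ is spanned by the differences. Each difference contains a monomial in the $x_{i,j}$ that occurs in no other. Hence $u_2u_3$, $u_3u_1$, $u_1u_2$ remain independent in $H^{10}(K;\BQ)$.

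Consider the $n$-manifold
\[
M_0=\coprod_{\omega\in\Omega}S^2_{1,\omega_1}\times\dots\times S^2_{m,\omega_m}\times S^d_\omega ,
\]
where $S^d_\omega$ is the $\omega$-th factor of $Z$, with its evident map to $K_0$. The classes $u_j$ and $x_{i,j}$ with $j\leq3$ vanish on $M_0$ and on $Z\subset K_0$. So both $M_0\to K_0$ and $Z\to K_0$ lift to $K$.

We now use surgery below the middle dimension \cite[Thm.~1.2]{Wall}: a map from a closed stably framed $n$-manifold to a connected complex with finite skeleta is framed bordant to an $\lfloor n/2\rfloor$-connected map. Let $M\to K$ be the result for $M_0\to K$. As $\lfloor n/2\rfloor\geq15$, the manifold $M$ is simply connected and $H^j(M)=H^j(K)$ for $j\leq14$. Assertions \eqref{Mlow}--\eqref{Mdim} follow from the K\"unneth formula for $K_0$ and the preceding discussion.

Let $\rho$ be induced by $Z\to K$. We have $H^d(M)=H^d(K_1)\op H^d(Z)$, and in this degree $\rho$ is the second projection. By bordism invariance, the left side of \eqref{top} may be computed on $M_0$. For $y=y_\omega$ it equals $\prod_i x_i(\omega_i)$. For $y\in H^d(K_1)$ it vanishes, since each component of $M_0$ maps to $K_1$ through a manifold of dimension $2m<n$.
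\end{proof}

\section{Review of actions of $\BZ/p$}\label{review}

Let $G=\langle g\rangle$ have prime order $p$ and act on a closed connected $n$-manifold $W$ with fixed set $F$. From now on, coefficients are in $k=\BF_p$ unless others are shown. Let $\sigma$ generate $H^1(BG)$, and let $t=\delta\sigma\in H^2(BG)$, where $\delta$ is the Bockstein. A \emph{lift} of $w\in H^*(W)$ is a class in $H^*_G(W)$ that restricts to $w$. We use the following standard facts.

\begin{enumerate}
\item[(B1)] There is a multiplicative spectral sequence $E_2^{a,j}=H^a(G;H^j(W))\Rightarrow H_G^{a+j}(W)$, and likewise over $\BZ$. For a $G$-module $A$, each $H^a(G;A)$ is a subquotient of $A$. For a $kG$-module $A$ and $a\geq1$, the map $t^a\colon A^G\to H^{2a}(G;A)$ is onto with kernel $(g-1)^{p-1}A$.
\item[(B2)] The restriction $H^j_G(W)\to H^j_G(F)$ is an isomorphism for $j>n$. Moreover $H^*_G(F)=H^*(F)\ot H^*(BG)$, and $H^*(F)$ is finite-dimensional \cite[Ch.~VII, \S1]{Bredon}.
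\item[(B3)] If $W$ is orientable over $k$, then the cohomology ring of each component of $F$ satisfies Poincar\'e duality over $k$, see \cite[Ch.~V]{Borel} or \cite{CS}.
\end{enumerate}

\begin{lemma}\label{dying}
Let $a\geq1$. The classes $w\in H^j(W)$ that have a lift $\wt w$ with $t^a\wt w=0$ form a subspace of dimension at most
\[
\rank\big(g^*-1\mid H^j(W)\big)+\sum_{l=j+1}^{j+2a-1}\dim H^l(W).
\]
\end{lemma}

\begin{proof}
For such a class, $t^aw\in E_2^{2a,j}$ is a permanent cycle that vanishes in $E_\infty$. The differentials arriving at this position start from $E_r^{2a-r,\,j+r-1}$ with $2\leq r\leq2a$. So the sum in the statement bounds the dimension of the space of all these $t^aw$. By (B1), the first term bounds the dimension of the kernel of $w\mapsto t^aw$.
\end{proof}

\section{The action on degree two cohomology}\label{actionsect}

For the rest of the paper, $N$ is as in Theorem~\ref{main}, $M$ is as in Proposition~\ref{Mprop}, and $G$ acts on a closed manifold $W$ homotopy equivalent to $N\# M$. With any coefficients,
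\[
H^j(W)=H^j(N)\op H^j(M)\qquad(0<j<n).
\]
Products between the two summands vanish. The inclusion of $H^*(M)$ is induced by a collapse map, and the projection $\pr$ onto it is restriction to the punctured $M$. Both preserve products of degree less than $n$. By universal coefficients,
\begin{equation}\label{Nsmall}
\dim H^j(N;k)\leq2\beta\qquad\text{for } j\leq5\text{ and for } j\geq n-7 .
\end{equation}

\begin{proposition}\label{trivial}
For $j=2$ and $j=4$ we have $(g^*-1)H^j(M;\BZ)\subseteq H^j(N;\BZ)$.
\end{proposition}

\begin{proof}
In this proof the coefficients are rational. Let $\phi$ be the restriction of $\pr\circ g^*$ to $H^{\leq14}(M)$. It preserves products. The groups $H^2(M;\BZ)$ and $H^4(M;\BZ)$ are free, and $H^4(M)$ is spanned by products by Theorem~\ref{forms}\eqref{formsQ}. So it suffices to prove that $\phi$ is the identity on $V=H^2(M)$.

\emph{The summand $H^2(N)$ is invariant.} If $w\in H^2(N)$, then $\dim wH^2(W)\leq\beta$. If $w\in H^2(W)$ has a nonzero component in $V_i$, then $\dim wV_j=b>\beta$ for $j\neq i$. Hence $g^*$ preserves $H^2(N)$, and $\phi|_V$ is the induced automorphism of $H^2(W)/H^2(N)$. It has finite order and preserves the kernel of the product $S^2V\to H^4(M)$.

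\emph{The blocks are invariant.} The annihilator in $V$ of an element of $V_i$ has dimension at least $b-c_i\geq2$. Suppose instead that $x=\sum x_l$ has two nonzero components $x_i,x_j$, and that $xy=0$. Then $x_i\ot y_l+y_i\ot x_l=0$ for all $l\neq i$. The case $l=j$ gives $y_i=\lambda x_i$, and then $y_l=-\lambda x_l$ for $l\neq i$. So the annihilator of $x$ has dimension at most one. Thus $\phi$ preserves $\bigcup V_i$ and permutes the $V_i$. The numbers $\dim V_iV_i=c_i$ are distinct, so $\phi$ preserves each $V_i$, together with the span of $\mu^i$. By Theorem~\ref{forms}\eqref{formsQ}, it acts on $V_i$ by a sign $\epsilon_i$.

\emph{The signs are trivial.} Apply $\phi$ to \eqref{signrel}. It follows that $\Lambda^2\phi$ acts on the three-dimensional space $\Lambda^2H^5(M)$ by the scalar $\epsilon_S=\prod_{i\in S}\epsilon_i$. Taking determinants gives $\epsilon_S^3=\det(\phi\mid H^5(M))^2$, so $\epsilon_S=1$. This holds for all $5$-element sets $S$, and $m>5$. Hence the $\epsilon_i$ are all equal, and as $5$ is odd they equal $1$.
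\end{proof}

We return to coefficients in $k$, so that $V_i=k^b$.

\begin{corollary}\label{lifts}
There are subspaces $U_i\subseteq V_i$ of codimension at most $2\beta$ and a linear choice of lifts $x\mapsto\wt x\in H^2_G(W)$ on $U=\bigoplus U_i$ such that
\begin{equation}\label{restr}
\wt x|_F=x|_F\ot1+a(x)\ot t,\qquad a(x)\in H^0(F).
\end{equation}
\end{corollary}

\begin{proof}
By Proposition~\ref{trivial}, the invariant classes in the integral block $\BZ^b$ are the kernel of a homomorphism to $H^2(N;\BZ)$. An invariant class lifts to $H^2_G(W;\BZ)$ if it is killed by $d_2$ and $d_3$. The first takes values in a subquotient of $H^1(W;\BZ)=H^1(N;\BZ)$. The second vanishes, because $H^3(G;\BZ)=0$. So the quotient of $\BZ^b$ by the subgroup of classes with an integral lift is generated by $2\beta$ elements. Let $U_i$ be the image of this subgroup modulo $p$, and lift a basis of $U_i$ by reductions of integral classes.

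Then $\delta\wt x=0$ for all $x\in U$. Write $\wt x|_F=x|_F\ot1+x'\ot\sigma+a(x)\ot t$. The component of $\delta\wt x|_F$ in $H^1(F)\ot t$ is $-x'\ot t$, so $x'=0$.
\end{proof}

\section{The weights at the fixed points}\label{weightsect}

Evaluating $a(x)$ at a point $f\in F$ gives a linear form $a_f\in U^*$, the \emph{weight} at $f$. Restriction to $H^*_G(\{f\})=H^*(BG)$ sends $\wt x$ to $a_f(x)t$.

\begin{lemma}\label{eigen}
For each $i$ and each $x\in U_i$ there are $\lambda\in k$ and a subspace $D'\subseteq U_i$ of codimension at most $4s+O(1)$ such that
\[
\wt x\,\wt y=\lambda t\,\wt y\qquad\text{for all } y\in D'.
\]
\end{lemma}

\begin{proof}
Let $Q$ be the kernel of $H^4_G(W)\to H^4(W)$. It contains $t\wt U=\{t\wt y: y\in U\}$, and it is filtered with quotients $E_\infty^{1,3}$, $E_\infty^{2,2}$, $E_\infty^{3,1}$, $E_\infty^{4,0}$. Since $H^1(M)=H^3(M)=0$, the first, third and fourth have dimension $O(1)$ by \eqref{Nsmall}. The image of $t\wt U$ in the second has codimension at most $\dim H^2(W)-\dim U=O(1)$. So $t\wt U$ has codimension $O(1)$ in $Q$.

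The equation $xy=0$ imposes at most $c_i$ conditions on $y\in U_i$, and it implies $\wt x\wt y\in Q$. Hence there are a subspace $D\subseteq U_i$ of codimension $O(1)$ and a linear map $L\colon D\to U$ with
\[
\wt x\,\wt y=t\,\wt{Ly}\qquad(y\in D).
\]
For $y,z\in D$, computing $\wt x\wt y\wt z$ in two ways gives $t\big(\wt{Ly}\,\wt z-\wt y\,\wt{Lz}\big)=0$. Therefore
\begin{equation}\label{inJ}
(Ly)z-y(Lz)\in J,
\end{equation}
where $J\subseteq H^4(W)$ is the subspace of Lemma~\ref{dying} for $j=4$ and $a=1$. By Proposition~\ref{trivial} and \eqref{Nsmall}, the rank of $g^*-1$ is at most $2\beta$ on each of $H^4(M)$ and $H^4(N)$. Also $\dim H^5(W)\leq2\beta+3$. Hence
\[
\dim J\leq 6\beta+3\leq e .
\]

Write $L=\sum_jL_j$ with $L_j\colon D\to V_j$. For $j\neq i$, the component of \eqref{inJ} in $V_j\ot V_i$ is $L_jy\ot z-L_jz\ot y$. Suppose $L_jy\neq0$ for some $y$. Modulo $V_j\ot y$, these components span a space of dimension $\dim D-1>e$ as $z$ varies, which is impossible. So $L$ takes values in $V_i$.

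Let $\Lambda\subseteq k^{c_i}$ be the annihilator of the projection of $J$ to the summand $k^{c_i}$ of $H^4(M)$. It has codimension at most $e$, and \eqref{inJ} shows that $L$ satisfies \eqref{selfadj} for $\mu^i$. By rigidity, $\rank(L-\lambda\Id_D)<4s$ for some $\lambda$. Take $D'=\ker(L-\lambda\Id_D)$.
\end{proof}

\begin{proposition}\label{pure}
There are subspaces $U_i'\subseteq U_i$, of codimension at most $9s$ in $V_i$, such that $\wt x|_F=x|_F\ot1$ for all $x\in U_i'$.
\end{proposition}

\begin{proof}
Let $\theta=4s+O(1)$ be the bound on the codimension in Lemma~\ref{eigen}, and regard the weights as forms on $U_i$. Restricting the identity of that lemma to $f\in F$ gives
\[
(a_f(x)-\lambda)\,a_f(y)=0\qquad(y\in D').
\]
So for every $x\in U_i$ there is a $\lambda$ such that the weights with $a_f(x)\neq\lambda$ span a space of dimension at most $\theta$.

Suppose there were $2\theta+2$ linearly independent weights. Choose $x$ on which $\theta+1$ of them take the value $0$ and the others take the value $1$. One of the two values differs from $\lambda$, a contradiction. Hence the common kernel $U'_i$ of all the weights has codimension at most $2\theta+1+2\beta\leq9s$ in $V_i$. The assertion follows from \eqref{restr}.
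\end{proof}

\section{Proof of Theorem~\ref{main}}\label{mainsect}

We must show that $G$ acts trivially. Suppose that $F\neq W$.

\subsection{Classes of high degree survive on the fixed set}

Let $P\subseteq H^{n-d}(M)$ be the span of the products $x_1\cdots x_m$ with $x_i\in U_i'$.

\begin{lemma}\label{survive}
The restriction $P\to H^{n-d}(F)$ has rank at least $5$.
\end{lemma}

\begin{proof}
By Proposition~\ref{Mprop}\eqref{Mtop}, pairing with $H^d(M)$ maps $P$ onto the tensor product of the projections of the $U_i'$ to the coordinates $4,\dots,b$. Since $b=40ms$,
\[
\dim P\geq(b-3-9s)^m\geq\Big(1-\frac{9sm}{b-3}\Big)|\Omega|\geq\frac34|\Omega| .
\]
By Proposition~\ref{Mprop}\eqref{Mdim}, Poincar\'e duality for $M$, and \eqref{Nsmall},
\[
\dim H^{n-d}(W)=|\Omega|+O(b^3),\qquad\sum_{l>n-d}\dim H^l(W)=O(b^3).
\]
The classes in $P$ are invariant, so $g^*-1$ has rank at most $\frac14|\Omega|+O(b^3)$ on $H^{n-d}(W)$.

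Let $z\in P$ restrict to zero on $F$. Write $z$ as a sum of products as above, and let $\wt z$ be the corresponding sum of products of lifts. By Proposition~\ref{pure}, $\wt z|_F=z|_F\ot1=0$. The class $t^4\wt z$ has degree $n-d+8>n$, so it vanishes by (B2). By Lemma~\ref{dying}, such $z$ form a space of dimension at most $\frac14|\Omega|+O(b^3)$. The rank in question is thus at least $\frac12(b-3)^m-O(b^3)$, which exceeds $5$ for large $s$.
\end{proof}

\subsection{Classes supported on the fixed set}\label{endsect}

If $W$ is orientable over $k$, put $W'=W$. Otherwise $p$ is odd, and we let $W'$ be the orientation double cover with the induced action of $G$. In both cases $W'$ is connected and orientable over $k$, and its fixed set $F'\neq W'$ is the preimage of $F$. The pullback $H^*(F)\to H^*(F')$ is injective, by the transfer in the second case. Let $z'$ denote the pullback to $W'$ of $z\in P$.

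Let $\iota\colon H^*(W',W'\setminus F')\to H^*(W')$ be the natural map, and let $B$ be its image in degree $d$. By Alexander duality, cup product gives a perfect pairing
\begin{equation}\label{alex}
H^l(W',W'\setminus F')\times H^{n-l}(F')\to k .
\end{equation}
Lemma~\ref{survive} therefore shows that the pairing $(y,z)\mapsto\langle yz',[W']\rangle$ on $B\times P$ has rank at least $5$.

Up to homotopy, $W'$ has one or two connected summands lying over $M$. Restriction to the $\alpha$-th of them, followed by $\rho$, gives a map $\rho_\alpha\colon H^{\leq14}(W')\to H^*(Z)$ that preserves products. The number $\langle yz',[W']\rangle$ is a signed sum of the corresponding numbers on these summands. By \eqref{top}, it depends on $y$ only through the classes $\rho_\alpha(y)$. Hence, for some $\alpha$,
\begin{equation}\label{three}
\dim\rho_\alpha(B)\geq3 .
\end{equation}

We now compute products in $B$. Let $F_j$ be the finitely many components of $F'$. The pairing \eqref{alex} identifies the $H^*(F_j)$-module $H^*(W',W'\setminus F_j)$ with the dual of $H^*(F_j)$. By (B3), this module is free on one homogeneous generator $\tau_j$. Its degree $r_j$ is positive, since $W'$ is connected and $F_j\neq W'$. Thus $B$ is spanned by the classes
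\[
\iota(v\tau_j),\qquad v\text{ in a basis of }H^{d-r_j}(F_j).
\]

We claim that $\rho_\alpha$ kills the product of any two distinct members of this list. If they belong to different components, their supports are disjoint and the product is already zero. If both belong to $F_j$, then $r_j<d$, because $H^0(F_j)$ is one-dimensional. Extending $v$ and $v'$ to a neighborhood of $F_j$, we get
\[
\iota(v\tau_j)\,\iota(v'\tau_j)=\pm\,\iota(vv'\tau_j^2)=\pm\,\iota(vv'\tau_j)\,\iota(\tau_j).
\]
This product has degree $2d\leq14$, and $\rho_\alpha(\iota(\tau_j))\in H^{r_j}(Z)=0$. The claim follows.

By \eqref{three} and the claim, there are linearly independent $w,w',w''\in H^d(Z)$ with $ww'=ww''=0$. But a nonzero class $w=\sum w_\omega y_\omega$ has an annihilator of dimension at most one in $H^d(Z)$. Indeed, if $w_{\omega_0}\neq0$ and $ww'=0$, then
\[
w_{\omega_0}w'_\omega+(-1)^dw_\omega w'_{\omega_0}=0\qquad(\omega\neq\omega_0),
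\]
so $w'$ is determined by $w'_{\omega_0}$. This contradiction shows that $F=W$.\qed

\begin{thebibliography}{99}

\bibitem{Bloomberg} E.~M. Bloomberg, \emph{Manifolds with no periodic homeomorphisms}, Trans. Amer. Math. Soc. \textbf{202} (1975), 67--78.

\bibitem{Borel} A. Borel, \emph{Seminar on transformation groups}, Annals of Mathematics Studies 46, Princeton University Press, 1960.

\bibitem{Bredon} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{CS} T. Chang and T. Skjelbred, \emph{Group actions on Poincar\'e duality spaces}, Bull. Amer. Math. Soc. \textbf{78} (1972), 1024--1026.

\bibitem{CRW} P.~E. Conner, F. Raymond, and P.~J. Weinberger, \emph{Manifolds with no periodic maps}, Proceedings of the Second Conference on Compact Transformation Groups, Part II, Lecture Notes in Math. 299, Springer, 1972, 81--108.

\bibitem{Ekedahl} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

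\bibitem{IE} A. Iarrobino and J. Emsalem, \emph{Some zero-dimensional generic singularities; finite algebras having small tangent space}, Compositio Math. \textbf{36} (1978), 145--188.

\bibitem{JLP} J. Jelisiejew, J.~M. Landsberg, and A. Pal, \emph{Concise tensors of minimal border rank}, Math. Ann. \textbf{388} (2024), 2473--2517.

\bibitem{Kreck} M. Kreck, \emph{Simply connected asymmetric manifolds}, J. Topol. \textbf{2} (2009), 249--261; corrigendum, J. Topol. \textbf{4} (2011), 254--255.

\bibitem{MH} J. Milnor and D. Husemoller, \emph{Symmetric bilinear forms}, Springer, 1973.

\bibitem{Olbermann} M. Olbermann, \emph{Conjugations on 6-manifolds}, Math. Ann. \textbf{342} (2008), 255--271.

\bibitem{PuppeDef} V. Puppe, \emph{Cohomology of fixed point sets and deformation of algebras}, Manuscripta Math. \textbf{23} (1978), 343--354.

\bibitem{Puppe6} V. Puppe, \emph{Simply connected 6-dimensional manifolds with little symmetry and algebras with small tangent space}, Prospects in Topology, Annals of Mathematics Studies 138, Princeton University Press, 1995, 283--302.

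\bibitem{PuppeSurvey} V. Puppe, \emph{Do manifolds have little symmetry?}, J. Fixed Point Theory Appl. \textbf{2} (2007), 85--96.

\bibitem{Schultz} R. Schultz, \emph{Group actions on hypertoral manifolds. II}, J. Reine Angew. Math. \textbf{325} (1981), 75--86.

\bibitem{Shaf} I.~R. Shafarevich, \emph{Deformations of commutative algebras of class 2}, Algebra i Analiz \textbf{2} (1990), no.~6, 178--196.

\bibitem{Wall} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., Mathematical Surveys and Monographs 69, American Mathematical Society, 1999.

\end{thebibliography}

\end{document}
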